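\documentclass{llncs}
\usepackage{amsmath,amssymb}

\def\MST{\mbox{MST}}
\def\OPT{\mbox{OPT}}

\title{Light Spanners and TSP Approximation Schemes Beyond Forbidden Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The metric TSP has efficient approximation schemes in graphs with a forbidden minor and in doubling metrics. Both schemes start from a light spanner, and then use a decomposition special to their setting. We show that small separators are enough. Call a family of weighted graphs \emph{separable} if, at every length scale, its shallow minors can be cut at few vertices into parts with a bounded number of long edges. We prove that every separable family has light spanners and an efficient polynomial-time approximation scheme for the metric TSP.

To our knowledge this gives the first approximation schemes for the TSP in unweighted graphs of polynomial expansion (such as 1-planar graphs and subgraphs of the three-dimensional grid), in low-density geometric graphs, and in unit ball graphs of any fixed dimension. It also recovers the minor-free and doubling cases, without the Robertson--Seymour theory. The new families cannot be cheaply contracted to bounded treewidth. Instead we repeatedly replace pieces with at most two attachments, solving each piece by $T$-joins.
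\end{abstract}

\section{Introduction}

\subsection{Light Spanners and Separators}

Let $G$ be a connected undirected graph on $n$ vertices, with a weight $w(e)>0$ on each edge. (Edges of weight zero can be contracted in advance.) A spanning subgraph is a \emph{$(1+\epsilon)$-spanner} if it stretches no distance by a factor above $1+\epsilon$. A family of weighted graphs has \emph{light spanners} if, for each $\epsilon>0$, its members have such spanners of total weight $O_\epsilon(\MST(G))$, where $\MST(G)$ is the weight of a minimum spanning tree. Grigni~\cite{Grigni} conjectured that a forbidden minor implies light spanners. Grigni and Hung~\cite{GH} proved this for bounded pathwidth, and Borradaile, Le and Wulff-Nilsen~\cite{BLW} proved it in full.

If all weightings are allowed then one can go no further, because tiny and huge weights simulate contraction and deletion. But many graphs come with their own weights. A road map with overpasses or a three-dimensional mesh may have large clique minors, while its edge lengths are far from arbitrary. So we place a condition on the graph and its weights together.

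\begin{definition}\label{def:sep}
An \emph{$R$-minor} of $G$ is a simple graph $M$ whose vertices are disjoint rooted subtrees of $G$, each of weighted radius at most $R$, and whose edges are edges of $G$ of weight at most $R$ joining these subtrees.

A family of weighted graphs is \emph{separable} if for each $\delta>0$ there is a bound $s(\delta)$ with the following property. For every $R>0$, every $R$-minor $M$ of a member has a set $S$ of at most $\delta|V(M)|$ vertices, such that each component of $M-S$ is incident to at most $s(\delta)$ edges of $M$ of weight at least $\delta R$. We also require that $S$ is computable in time $O_\delta(1)\cdot n^{O(1)}$.
\end{definition}

The definition passes to subgraphs. It does not count edges much lighter than $R$, so in an unweighted graph it restricts only the minors of bounded depth.

\subsection{Motivation}

In the \emph{metric TSP} we seek a closed walk through all vertices of $G$ with the least weight $\OPT(G)$. An \emph{EPTAS} finds one of weight at most $(1+\epsilon)\OPT(G)$ in time $O_\epsilon(1)\cdot n^{O(1)}$. Since $\MST(G)\le\OPT(G)$, two steps suffice:
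\begin{enumerate}
\item Replace $G$ by a light spanner $G'$.
\item For a small constant $\alpha$, find a tour of weight at most $\OPT(G')+\alpha\, w(G')$.
\end{enumerate}

Step~1 is now well understood: Le and Solomon~\cite{LS} derive it from a sparsity hypothesis alone. Step~2 has needed much more structure. The planar case was developed in \cite{GKP,AGKKW,Klein}. For a forbidden minor, Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK} use the Robertson--Seymour theory to contract a small fraction of the weight and reach bounded treewidth. Later schemes for the subset TSP, in minor-free graphs~\cite{CFKL} and in intersection graphs of fat objects in the plane~\cite{KM}, also pass through bounded treewidth. Doubling metrics have their own hierarchical method~\cite{BGK,Gottlieb}.

For local problems such as independent set and dominating set, small separators already give approximation schemes~\cite{LT,HQ}. For the TSP there is a visible obstacle. Take a cubic expander and subdivide every edge equally, many times. The result is 1-planar (it can be drawn with at most one crossing per edge) and has small separators. Yet its treewidth stays large after we contract any small fraction of its edges. Cutting at a separator does not help, since restoring even degrees can cost a constant fraction of the tour. Even for unweighted 1-planar graphs, the only earlier guarantees we know are constant factors for general graphs, such as that of Seb\H{o} and Vygen~\cite{SV}.

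\subsection{Our Work}

We show that Definition~\ref{def:sep} is enough for both steps.

\begin{theorem}\label{thm:main}
Every separable family has light spanners, computed by the greedy algorithm, and a deterministic EPTAS for the metric TSP.
\end{theorem}

To state the consequences we need two terms. A subgraph-closed class has \emph{strongly sublinear separators} if its $n$-vertex members have balanced separators of size $O(n^{1-c})$, for some $c>0$. Next, suppose the vertices of $G$ are given as points in a metric space of doubling dimension $d$, such as $\mathbb{R}^{O(1)}$. We say $G$ has \emph{low density} if each edge weighs at least the distance between its ends, and each ball of radius $\rho$ contains an end of at most $\lambda$ edges with weight in $[\rho,2\rho]$. Here $d$ and $\lambda$ are constants. Low density is a standard model for road networks~\cite{CDGNW}; it allows crossings and an arbitrary spread of lengths.

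\begin{corollary}\label{cor:main}
The metric TSP has an EPTAS in each of the following.
\begin{enumerate}
\item[(a)] Any class with strongly sublinear separators, with unit weights or weights of bounded ratio.
\item[(b)] Low-density graphs.
\item[(c)] Unit ball graphs in bounded doubling dimension: points within distance one are joined by an edge, weighted by that distance.
\item[(d)] Doubling metrics, and arbitrarily weighted graphs with a forbidden minor.
\end{enumerate}
\end{corollary}

Part (d) was known, with a far better dependence on $\epsilon$. We believe (a), (b) and (c) are new. In these cases the graph need not exclude a minor, and its shortest path metric need not be doubling. Part (a) covers $k$-planar graphs~\cite{GB} and subgraphs of grids in any fixed dimension.

The subdivided expander suggests our method. Making a tour cover every edge of a long path costs relatively little, so on that graph the TSP is nearly a Chinese postman problem. We show that this is the only obstacle. A region with a small boundary is either \emph{thick}, and then its boundary can be joined up cheaply, or it contains a \emph{thin} stretch with just two ends. Either way we can solve a piece and replace it by something much lighter, and the lost weight pays for the error. The pieces may have large treewidth. What we bound is the number of their edges that matter for connectivity; the rest is a parity problem.

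Several ingredients have earlier sources. Our lightness proof is a short variant of the credit argument in \cite{BLW,LS}, and we claim no novelty for Step~1. Replacing a piece with few attachments is in the spirit of protrusion replacement~\cite{Meta}. The thick/thin alternative is a finite analogue of the fact that amenable Cayley graphs have invariant spanning trees with at most two ends~\cite{BLPS}.

\section{Preliminaries}

A \emph{$\rho$-net} is a maximal set of vertices at pairwise distance more than $\rho$. A shortest path forest grown from it partitions the vertices into \emph{Voronoi trees} of radius at most $\rho$.

The \emph{greedy $(1+\epsilon)$-spanner}~\cite{ADDJS} scans the edges by increasing weight, and keeps $e$ when the current distance between its ends exceeds $(1+\epsilon)w(e)$. It contains a minimum spanning tree. By considering the last edge added to a cycle, we get
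\begin{equation}\label{eq:girth}
w(P)>(1+\epsilon)\,w(e)\quad\mbox{whenever $e+P$ is a cycle of the greedy spanner.}
\end{equation}

\subsection{Separable Families}

\begin{lemma}\label{lem:sparse}
Let $M$ be an $R$-minor of a graph in a separable family, with all edge weights at least $R/2$. Then $|E(M)|\le\sigma|V(M)|$, where $\sigma=2s(1/2)$.
\end{lemma}
\begin{proof}
Take $S$ for $\delta=1/2$. At most $s(1/2)|V(M)|$ edges have an end outside $S$. Apply induction to $M[S]$, which has at most half the vertices. \qed
\end{proof}

\begin{lemma}\label{lem:examples}
Graphs with a forbidden minor are separable, as are the families in Corollary~\ref{cor:main}(a) and (b).
\end{lemma}
\begin{proof}
We use a theorem of Dvo\v{r}\'ak and Norin~\cite{DN}. A subgraph-closed class has strongly sublinear separators if and only if it has \emph{polynomial expansion}: the average degree of its depth-$r$ minors is bounded by a polynomial in $r$.

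First suppose $M$ itself lies in such a class. It has $O(|V(M)|)$ edges, so at most $\delta|V(M)|/2$ vertices have degree above some $\Delta=O(1/\delta)$. Put these in $S$ and delete them. By recursive separation~\cite{LT}, any $n'$-vertex subgraph breaks into components of size at most $s_0=s_0(\delta)$ after deleting $\delta n'/(4\Delta)$ vertices. By averaging, the remaining graph has a connected set $U$ with $|U|\le s_0$ and at most $\delta|U|/2$ neighbors. Exhaustive search finds one in time $\Delta^{O(s_0)}n$. Put its neighbors in $S$, delete them along with $U$, and repeat. In the end $|S|\le\delta|V(M)|$, and each component of $M-S$ is incident to at most $\Delta s_0$ edges.

This handles a forbidden minor, since those classes have separators of size $O(\sqrt n)$~\cite{AST}. For (a), let the weights lie in $[1,b]$. If $R>b/\delta$ then $S=\emptyset$ works. Otherwise $M$ is a minor of depth at most $b/\delta$. A shallow minor of a shallow minor is shallow, so for fixed $\delta$ these graphs $M$ form a class of polynomial expansion, and the routine above applies.

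For (b), place each vertex of $M$ at the root of its subtree. Adjacent vertices are then within ambient distance $3R$. Let $D=3Rk$ for an integer $k$, and take a $D$-net of these points in the ambient metric. Around each net point, divide the radii from $D$ to $2D$ into $k$ shells of width $3R$, and put the least populated shell in $S$. A point is within $2D$ of only $2^{O(d)}$ net points, so $|S|\le\delta|V(M)|$ for $k=2^{O(d)}/\delta$. No component of $M-S$ can cross a chosen shell, so each lies in a ball of radius $2D$. By low density it is incident to at most $\lambda(k/\delta)^{O(d)}$ edges with weight in $[\delta R,R]$. \qed
\end{proof}

\subsection{Networks and Pieces}

As we simplify $G$, an edge will stand for a solved part of the instance. A \emph{network} over $G$ is a connected loopless multigraph $H$ on a subset of $V(G)$, with the following data.

Each edge $e$ has a \emph{route}, a path in $G$ between its ends. Routes are edge-disjoint, and their interiors are disjoint from each other and from $V(H)$. The \emph{length} $\ell(e)$ is the weight of the route, and the \emph{gap} $\nu(e)\le\ell(e)$ is the weight of its heaviest edge. Each edge also has three costs, satisfying
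\begin{equation}\label{eq:costs}
\begin{gathered}
c_e(1)\le c_e(0)+\ell(e),\qquad c_e(2)\le c_e(1)+\ell(e),\\
c_e(0)\le c_e(2)\le c_e(0)+2\nu(e).
\end{gathered}
\end{equation}
A \emph{tour} of $H$ is a choice of multiplicities $x_e\in\{0,1,2\}$ forming a connected spanning multigraph with even degrees. Its cost is $\sum_e c_e(x_e)$ plus a constant offset. The TSP on $G$ is the network $H=G$ with $c_e(i)=i\cdot w(e)$.

We call $e$ \emph{passive} if $c_e(0)=c_e(2)$, and \emph{free} if its three costs are equal. We can make $e$ passive by raising $c_e(0)$ to $c_e(2)$; this raises the optimum by at most $2\nu(e)$. We can make it free by raising all three costs to their maximum; this raises the optimum by at most $2\ell(e)$. Both changes preserve (\ref{eq:costs}), and neither makes any tour cheaper.

For an edge set $Q$, let $\ell(Q)$ be its total length. Its \emph{boundary} $\partial Q$ is the set of vertices incident both to $Q$ and to an edge outside $Q$. A \emph{piece} is a connected edge set $Q$ together with a forest $X$ in $Q$, such that $X$ consists of one or two trees and contains $\partial Q$. A tree may be a single vertex.

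Suppose the edges of $X$ are free, and $X$ has two trees. In $Q/X$ they become vertices $a_1,a_2$. Define the least cost of multiplicities on $Q/X$ of each of three types:
\begin{description}
\item[$\gamma(0)$:] all degrees are even, and every vertex is connected to $a_1$ or $a_2$;
\item[$\gamma(1)$:] exactly $a_1$ and $a_2$ have odd degree, and all vertices are connected;
\item[$\gamma(2)$:] all degrees are even, and all vertices are connected.
\end{description}
Let $P$ be a shortest path in $Q$ between the two trees. To \emph{replace} the piece, we delete everything in $Q$ outside $X$, and add one edge $e^*$ with costs $\gamma$, routed along $P$. If $X$ has only one tree, we add no edge and let $P$ be empty; we just add the least cost of a tour of $Q/X$ to the offset.

\begin{lemma}\label{lem:replace}
Replacing a piece yields a network with the same optimum. Given the optimal solutions on $Q/X$, any tour of the new network lifts to a tour of the old one with no greater cost.
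\end{lemma}
\begin{proof}
We treat two trees; one tree is the same but simpler. Restrict a tour of $H$ to $Q/X$. Every vertex is connected to $a_1$ or $a_2$, and all other vertices have even degree. If $a_1,a_2$ are odd then they are connected to each other. So the restriction has one of the three types. Give $e^*$ multiplicity $1$ in the odd case, $2$ in the even connected case, and $0$ otherwise. Conversely, given the multiplicity $i$ of $e^*$, insert a solution attaining $\gamma(i)$.

In both directions the total degree on each tree of $X$ stays even. So we can choose multiplicities in $\{1,2\}$ on its free edges to make every degree even. The result is connected, and its cost has not increased.

It remains to check (\ref{eq:costs}) for $e^*$. Flip the multiplicities along $P$ by $0\mapsto1$, $1\mapsto2$, $2\mapsto1$. This costs at most $\ell(P)$, and it takes type 0 to type 1 and type 1 to type 2. Clearly $\gamma(0)\le\gamma(2)$. Finally, if a solution of type 0 has two components, then some edge of $P$ joins them. Raising its multiplicity from 0 to 2 costs at most $2\nu(e^*)$. \qed
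\end{proof}

Call an edge of $Q/X$ \emph{critical} if its ends are not joined by a path of passive edges in $Q/X$.

\begin{lemma}\label{lem:solve}
If $Q/X$ has at most $k$ critical edges, we can replace the piece in time $2^k n^{O(1)}$. When $X$ is one tree, it is enough that each component of $Q-V(X)$ is incident to at most $k$ critical edges.
\end{lemma}
\begin{proof}
We may assume every passive edge has positive multiplicity. Guess the set $B$ of critical edges with positive multiplicity, and check that $B$ and the passive edges give the required connectivity. Now each edge is either odd, at cost $c_e(1)$, or even. Even costs $c_e(2)$ for passive edges and edges of $B$, and $c_e(0)$ for the others. Choosing the odd edges is a minimum $T$-join problem with weights of arbitrary sign, which takes polynomial time~\cite[Ch.~29]{Schrijver}. When $X$ is one tree, the components of $Q-V(X)$ are independent subproblems. \qed
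\end{proof}

A \emph{step} chooses a piece, makes $X$ free, makes a set $Y\subseteq Q$ passive, and replaces the piece. We define
\[
\mbox{loss}=2\ell(X)+2\sum_{e\in Y}\nu(e),\qquad
\mbox{gain}=\ell(Q)-\ell(X)-\ell(P).
\]
The optimum rises by at most the loss, and the total length of the network falls by the gain. A step with positive gain also reduces the number of edges.

\section{Main Argument}
\label{sec:main}

\begin{proof}[of Theorem~\ref{thm:main}]
Let $G'$ be the greedy $(1+\epsilon/2)$-spanner of $G$. By Lemma~\ref{lem:light} below, $w(G')\le f\cdot\MST(G)$, where $f$ depends only on $\epsilon$ and the family. Choose a constant $\alpha\le\min(1/30,\epsilon/(128f))$ with $1/\alpha$ an integer.

Start with the network $G'$, and apply Lemma~\ref{lem:step} below until no edges remain. This takes at most $|E(G')|$ steps. All costs remain sums of input weights with coefficients in $\{0,1,2\}$, so they have polynomial size. The gains sum to $w(G')$, and so the losses sum to at most $64\alpha\,w(G')$. Lifting the empty tour back through the steps, we get a tour of weight at most
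\[
\OPT(G')+64\alpha\,w(G')\le(1+\epsilon/2)\OPT(G)+(\epsilon/2)\MST(G)\le(1+\epsilon)\OPT(G).
\]
\qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:main}]
Lemma~\ref{lem:examples} covers all but doubling metrics and unit ball graphs. In these two cases take the greedy $(1+\epsilon)$-spanner, with $\epsilon\le1$. Suppose it has distinct edges $e=uv$ and $e'=u'v'$ with $\rho\le w(e')\le w(e)\le2\rho$, where $u'$ is within $\epsilon\rho/4$ of $u$ and $v'$ is within $\epsilon\rho/4$ of $v$. Each close pair is equal or adjacent in $G$, so it has spanner distance at most $\epsilon\rho/2$. Then the detour through $e'$ violates (\ref{eq:girth}). By the doubling property, the spanner therefore has low density with $\lambda=\epsilon^{-O(d)}$. Apply Theorem~\ref{thm:main} to it. \qed
\end{proof}

\begin{lemma}\label{lem:light}
In a separable family, for $0<\epsilon\le1$, the greedy $(1+\epsilon)$-spanner $G'$ has weight $O(1+\sigma\epsilon^{-2}\log(2/\epsilon))\cdot\MST(G)$.
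\end{lemma}
\begin{proof}
Regard each edge of $G'$ as a segment of length $w(e)$, so that a subtree may end inside an edge. Let $T_0\subseteq G'$ be a minimum spanning tree. Put $\beta=\epsilon/36$ and $q=\lceil\log_2(5/\beta)\rceil$. A \emph{skeleton at scale $R$} is a tree $T$ in $G'$ such that every vertex is within $\beta R$ of $T$, and every edge whose interior meets $T$ is in $T_0$ or is lighter than $R$. Note that $T_0$ is a skeleton at every scale.

Let $F$ be the set of edges outside $T_0$ with weight in $[R,2R)$. Given a skeleton $T$ at scale $R$, we will build a skeleton $T'$ at scale $2^qR$ with
\begin{equation}\label{eq:drop}
w(F)\le O(\sigma/\epsilon^2)\cdot(w(T)-w(T')).
\end{equation}
Over the scales $R=2^j$ with $j$ in one residue class modulo $q$, the right side telescopes. Summing over the $q$ classes then proves the lemma. We may assume $F\ne\emptyset$.

\emph{Pruning.} Root $T$ anywhere. Let $T^-$ consist of the root and the points having a descendant at distance at least $\beta R$. Each vertex $v$ has a point $v'\in T^-$ within distance $2\beta R$. Below each nonroot leaf of $T^-$ we have removed length at least $\beta R$. So if $T^-$ splits into $p$ paths at its root and branch points, then $w(T)-w(T^-)\ge p\beta R/2$.

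\emph{Counting.} Take the Voronoi trees of a $5\beta R$-net in $G'$. By (\ref{eq:girth}), no edge of $F$ has both ends in one tree, and no two edges of $F$ join the same pair of trees. Let $Z$ be the set of roots of trees meeting $F$. Lemma~\ref{lem:sparse}, applied to a $2R$-minor, gives $|F|\le\sigma|Z|$.

The points $z'$ for $z\in Z$ are more than $\beta R$ apart. On each of the $p$ paths, discard those within $3R$ of an end, and select a maximal subset of the rest spaced more than $6R$ apart along the path. If we select $k$ points in all, then $|Z|=O((p+k)/\beta)$. Each selected $z'$ is the midpoint of an unbranched segment $I_z\subseteq T^-$ of length $6R$, and these segments are disjoint.

\emph{Exchanging.} For each selected $z$, take $e=uv\in F$ with $u$ in the Voronoi tree of $z$. Its \emph{chord} is the walk $z',z,u,v,v'$, using $e$ from $u$ to $v$ and shortest paths elsewhere. The chord has length at most $w(e)+9\beta R=w(e)+\epsilon R/4$. Neither $T^-$ nor these shortest paths meet the interior of $e$. So by (\ref{eq:girth}), the path in $T^-$ from $z'$ to $v'$ has length at least $w(e)+3\epsilon R/4$.

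Each chord ends in at most one other segment. These conflicts form a digraph of outdegree at most one, which is 3-colorable. Hence we can keep at least $k/3$ chords, none ending in the segment of another.

Add them one at a time, as new abstract edges. If $v'\in I_z$, delete the open arc of $I_z$ between $z'$ and $v'$. Otherwise, before the chord is added, a path from $z'$ to $v'$ begins with an entire half of $I_z$; delete that open half. Either way the graph stays connected, and we save at least $\epsilon R/2$.

The result maps to a connected subset of $G'$ that is within $5R\le\beta2^qR$ of every vertex. Any edge it newly meets is lighter than $2R$. Delete open edges on cycles to obtain the skeleton $T'$. We have saved at least $(p+k)\beta R/2$, while $w(F)\le2R\sigma|Z|=O(\sigma R(p+k)/\beta)$. This proves (\ref{eq:drop}). \qed
\end{proof}

\begin{lemma}\label{lem:step}
Let $\alpha\le1/30$, with $1/\alpha$ an integer. Let $H$ be a network with at least one edge, over a graph in a separable family. In time $O_\alpha(1)\cdot n^{O(1)}$ we can perform a step that reduces the number of edges, and whose loss is at most $64\alpha$ times its gain.
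\end{lemma}

The rest of this section proves Lemma~\ref{lem:step}. We use these constants, which depend only on $\alpha$:
\[
\begin{gathered}
A=2/\alpha,\qquad a=240A/\alpha,\qquad J=12Aa,\qquad L=3a\cdot2^{J+1},\\
\delta=\frac1{AL}=\frac{\alpha}{2L},\qquad
\eta=\Bigl(\frac{\alpha}{25A}\Bigr)^{3/\delta},\qquad
\theta=\frac{\delta\eta}{4}.
\end{gathered}
\]

\emph{Choosing a scale.} Let $R$ be the least edge length for which some nonempty set $C$ of edges, each of length at most $R$, satisfies $R|\partial C|\le\delta\,\ell(C)$. Such an $R$ exists, since $E(H)$ has empty boundary. We can find $R$ and $C$ by minimum cut computations, because $|\partial C|$ is a hypergraph cut function on the ground set $E(H)$.

Some component of $C$ satisfies the same inequality, so assume $C$ is connected. By minimality it has an edge of length $R$. Rescale so that $R=1$. Now $|\partial C|\le\delta\,\ell(C)$, and minimality also gives
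\begin{equation}\label{eq:minimal}
\delta\,\ell(D)\le\rho\,|\partial D|\quad\mbox{if $\rho<1$ and all edges of $D$ have length at most $\rho$.}
\end{equation}
This lets us ignore very short edges, however many scales they occupy.

\begin{lemma}\label{lem:short}
Let $D\subseteq C$ be nonempty, with longest edge length $r$. Call an edge of $D$ \emph{short} if its length is at most $\eta r$. If $r|\partial D|\le24A\,\ell(D)$, then the short edges of $D$ have total length at most $\alpha\,\ell(D)$.
\end{lemma}
\begin{proof}
Let $\Phi(\rho)=\rho|\partial D|+\sum_{e\in D}\min(\ell(e),\rho)$. This function is continuous and piecewise linear. Its slope $\Phi'(\rho)$ is $|\partial D|$ plus the number of edges of $D$ longer than $\rho$. The set $D_\rho$ of the other edges of $D$ has at most $2\Phi'(\rho)$ boundary vertices. So for $\rho<r$, inequality (\ref{eq:minimal}) gives
\[
\Phi(\rho)=\ell(D_\rho)+\rho\,\Phi'(\rho)\le(3/\delta)\,\rho\,\Phi'(\rho).
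\]
Integrating $\Phi'/\Phi$ from $\eta r$ to $r$, we get
$\Phi(\eta r)\le\eta^{\delta/3}\Phi(r)\le\eta^{\delta/3}\cdot25A\,\ell(D)=\alpha\,\ell(D)$. The short edges have total length at most $\Phi(\eta r)$. \qed
\end{proof}

From here on, distances are measured inside $C$, using the lengths $\ell$. Let $N$ be a $4L$-net of $C$. We call $C$ \emph{thick} if $|N|-1\le\alpha\,\ell(C)/L$, and \emph{thin} otherwise. The next two lemmas give the required step in each case.

\begin{lemma}\label{lem:thick}
Lemma~\ref{lem:step} holds when $C$ is thick.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:short}, the short edges of $C$ (those of length at most $\eta$) have total length at most $\alpha\,\ell(C)$. There are at most $\ell(C)/\eta$ other edges.

Take the Voronoi trees of an $\eta$-net of $C$. They use only short edges. There are at most $2\ell(C)/\eta$ of them: if there are two or more, the balls of radius $\eta/2$ around their roots are disjoint, and each contains length at least $\eta/2$ when edges are viewed as segments.

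These trees define a $2$-minor $M$ of the original graph, as follows. Expand each Voronoi tree along its routes. For each pair of trees adjacent in $C$, choose a joining edge with the largest gap. The heaviest edge of its route becomes an edge of $M$, and the two remaining parts of the route are added to the trees at their ends.

Apply Definition~\ref{def:sep} to $M$ with parameter $\theta$, obtaining a set $S$ of trees. Add to $S$ every tree incident to more than $1/\theta$ edges of $C$ that are not short. Then
\[
|S|\le\theta\cdot2\ell(C)/\eta+2\theta\cdot\ell(C)/\eta=\delta\,\ell(C).
\]

We now join up $\partial C$ and $S$. First connect $N$, using $|N|-1$ paths of length at most $8L+1\le9L$. Then connect each vertex of $\partial C$, and the root of each tree in $S$, to $N$ by a path of length at most $4L$. Finally add the trees in $S$ themselves. Let $X$ be a spanning tree of this union. Then
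\[
\ell(X)\le9\alpha\,\ell(C)+4L\cdot2\delta\,\ell(C)+\alpha\,\ell(C)=14\alpha\,\ell(C).
\]

Our piece is $Q=C$ with the single tree $X$. Let $Y$ consist of the edges of $C$ that are short or have gap less than $2\theta$. An edge of $Y$ that is not short has $\nu(e)<2\theta\le\alpha\,\ell(e)$. So the gaps in $Y$ sum to at most $2\alpha\,\ell(C)$. The loss is at most $32\alpha\,\ell(C)$, and the gain is at least $(1-14\alpha)\ell(C)\ge\ell(C)/2$.

It remains to solve the piece. Each component of $C-V(X)$ lies within the trees of one component of $M-S$. A critical edge incident to it is not short, has gap at least $2\theta$, and joins two different Voronoi trees. The edge of $M$ between those trees then has weight at least $2\theta$, so there are at most $s(\theta)$ such pairs of trees. One tree in each pair is outside $S$, so the pair accounts for at most $1/\theta$ critical edges. Thus Lemma~\ref{lem:solve} applies with $k=s(\theta)/\theta$. \qed
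\end{proof}

\begin{lemma}\label{lem:thin}
Lemma~\ref{lem:step} holds when $C$ is thin.
\end{lemma}
\begin{proof}
The balls of radius $L$ around the points of $N$ are disjoint, and no edge of $C$ touches two of them. Since $|\partial C|\le\delta\,\ell(C)<|N|/2$, more than half of them avoid $\partial C$. Among these choose one, with center $v_0$, whose incident edges have total length at most $2\ell(C)/|N|\le AL$. Every edge of $H$ incident to this ball belongs to $C$.

Let the \emph{height} $h(v)$ be the distance from $v_0$. Let $K$ be a shortest path from $v_0$ to another point of $N$, and let $d_K(v)$ be the distance from $v$ to $K$.

\emph{Choosing a window.} For each of the $J$ values $\rho=4,8,\dots,2^{J+1}$, consider the layer of edges whose two ends are in the ball and have $d_K\in(\rho,2\rho]$. These layers are disjoint, so fix a $\rho$ whose layer has length at most $AL/J$. Put $W=a\rho$, and divide the heights $(0,L]$ into $L/(3W)$ half-open \emph{windows} of size $3W$.

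An edge $uv$ \emph{crosses} $t$ if $h(u)\le t<h(v)$. Let $m(t)$ count such edges, so $\int_0^L m(t)\,dt\le AL$. A window is \emph{crowded} if the integral of $m$ over it exceeds $12AW$. Fewer than a quarter of the windows are crowded.

A window is \emph{wide} if some path, with all its heights in the window, leads from $K$ to a vertex with $d_K>2\rho$. Edges have length at most one, so such a path uses length at least $\rho-2\ge\rho/2$ in our layer. Different windows use different edges. Hence at most $2AL/(J\rho)=\frac12\cdot L/(3W)$ windows are wide.

Fix a window that is neither crowded nor wide. Choose $t_1$ in its first third and $t_2$ in its last third, with $m(t_1),m(t_2)\le12A$.

\emph{The piece.} The vertices of $K$ with height in $(t_1,t_2]$ form a subpath, from $k_1$ to $k_2$ say, of length at least $W-2$. In the subgraph induced by all vertices with height in $(t_1,t_2]$, let $U$ be the component containing this subpath. Let $D$ be the set of edges with both ends in $U$. Every vertex of $U$ has $d_K\le2\rho$, because the window is not wide.

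Any edge of $H$ leaving $U$ crosses $t_1$ or $t_2$, so $|\partial D|\le24A$. Suppose it crosses $t_i$, and $u$ is its end in $U$. Then $|h(u)-h(k_i)|\le1$, and $u$ is within $2\rho$ of $K$. Since $K$ is a shortest path from $v_0$, the distance from $u$ to $k_i$ is at most $4\rho+1\le5\rho$.

Let $X_i$ be a shortest path tree from $k_i$ to these at most $12A$ vertices. The trees $X_1,X_2$ are disjoint, as $W-2>10\rho$. Put $X=X_1\cup X_2$ and $Q=D\cup X$. This is a piece, and
\[
\ell(X)\le120A\rho=\alpha W/2\le\alpha\,\ell(Q).
\]

We first check that pieces inside $D$ can be solved. Let $D'\subseteq D$ be nonempty, with $|\partial D'|\le24A$ and longest edge length $r$. Lemma~\ref{lem:short} applies, so making the short edges of $D'$ passive loses at most $2\alpha\,\ell(D')$. Also $\ell(D')\le24Ar/\delta$. For $r<1$ this follows from (\ref{eq:minimal}), and for $r=1$ from $\ell(D')\le AL=1/\delta$. So at most $24A/(\delta\eta)$ edges of $D'$ are not short, as Lemma~\ref{lem:solve} requires.

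\emph{Making a gain.} Call an edge of $Q$ a \emph{bridge} if it separates $X_1$ from $X_2$ in $Q$.

Suppose there is at most one bridge. Then two paths between the trees share at most that edge, by Menger's theorem. So the shortest one, $P$, has $\ell(P)\le(\ell(Q)+1)/2\le\frac23\ell(Q)$. We make the short edges of $D$ passive and replace $(Q,X)$. The loss is at most $4\alpha\,\ell(Q)$, and the gain is at least $(\frac13-\alpha)\ell(Q)\ge\ell(Q)/4$.

Otherwise let $e_1,e_2$ be consecutive bridges along $P$, and let $D'$ be the part of $Q$ between them. This part is disjoint from $X$. It meets the rest of $H$ only at an end $b_1$ of $e_1$ and an end $b_2$ of $e_2$.

If $D'$ has no edges, then $b_1=b_2$ has degree two in $H$. We replace the piece $\{e_1,e_2\}$, taking its two outer vertices as the forest. This has zero loss and zero gain, and it removes an edge.

If $D'$ has edges, then either $b_1=b_2$, or $D'$ contains two edge-disjoint paths between them. We make the short edges of $D'$ passive and replace $D'$, taking the vertices $b_1,b_2$ as the forest. The loss is at most $2\alpha\,\ell(D')$, and the gain is at least $\ell(D')/2$. \qed
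\end{proof}

\section{Conclusion and Further Work}

Our running time is of theoretical interest only. Even for planar graphs, the bound we obtain is triply exponential in a power of $1/\epsilon$. One exponential comes from the layers in Lemma~\ref{lem:thin}, and another from Lemma~\ref{lem:short}. It would be good to have a singly exponential bound, at least for Corollary~\ref{cor:main}(a).

We used separators only in Lemma~\ref{lem:thick}; the spanner needed just the edge count in Lemma~\ref{lem:sparse}. In unweighted graphs, a polynomial bound on the density of shallow minors already implies separators. We leave open whether a polynomial bound on the density of long edges in $R$-minors is enough for an approximation scheme in weighted graphs.

For a forbidden minor, one may choose the weights arbitrarily, and one may ask the tour to visit only a given subset of vertices~\cite{CFKL}. Neither freedom extends to Corollary~\ref{cor:main}(a).

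\begin{theorem}\label{thm:hard}
Unless $\mathrm{P}=\mathrm{NP}$, there is no polynomial-time approximation scheme for the metric TSP in 1-planar graphs with arbitrary nonnegative weights, nor for the subset TSP in 1-planar graphs with unit weights.
\end{theorem}
\begin{proof}
The TSP in complete graphs with weights 1 and 2 has no such scheme~\cite{PY}. Draw an instance in the plane with straight edges in general position. Subdivide each edge $e$ into $n^2w(e)$ parts, each crossed at most once. The result is 1-planar.

For the first claim, give one part of $e$ the weight $w(e)$, and its other parts weight zero. Contracting the zero edges recovers the instance, so the optimum is unchanged. For the second claim, use unit weights and require only the original vertices. All distances between them are multiplied by $n^2$. \qed
\end{proof}

\end{document}
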